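# A rigid body in a planar viscous fluid: Lamb–Oseen asymptotics for every shape and every circulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a rigid body of arbitrary shape moving freely in a two-dimensional Navier–Stokes fluid. We prove that every finite-energy perturbation of a Lamb–Oseen vortex decays to zero in $L^2$, with no restriction on the size of the perturbation or of the circulation. Perturbations in $L^q$, $1<q<2$, decay at the rate of the heat equation, and the body then stays in the vortex core. We also identify the vanishing-body limit for arbitrary circulation. The proofs cover fixed obstacles too, for which these convergence results were known only for small circulation.

## 1. Introduction

### 1.1. The problem

The viscosity and the fluid density equal one. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$, $\|\cdot\|=\|\cdot\|_2$, $x^\perp=(-x_2,x_1)$, and
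$$K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \Theta(t,x)=K(x)\big(1-e^{-|x|^2/4t}\big),\qquad G=\operatorname{curl}\Theta=\frac{e^{-|x|^2/4t}}{4\pi t}.$$
The field $\alpha\Theta$ is the Lamb–Oseen vortex of circulation $\alpha$.

Let $S\subset B(0,1)$ be the closure of a smooth bounded open set, with connected complement. The restriction on its size is a normalization by scaling. We treat two models.

**Free body.** The set $S$ is connected. It has a density $\rho_S$ bounded above and below by positive constants, mass $m_S$, moment of inertia $j_S$, and centre of mass $0$. At position $\xi=(h,\theta)$ it occupies $S_\xi=h+R_\theta S$, where $R_\theta$ is the rotation by $\theta$. The equations are
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \operatorname{div}u=0\quad\text{outside }S_{\xi(t)},$$
$$u=h'+\theta'(x-h)^\perp\quad\text{on }S_{\xi(t)},\tag{1.1}$$
$$m_Sh''=-\int_{\partial S_\xi}\Sigma n,\qquad j_S\theta''=-\int_{\partial S_\xi}(x-h)^\perp\cdot\Sigma n.$$
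Here $\Sigma=\nabla u+\nabla u^T-pI$, and $n$ points into the body. We denote by $\rho$ the global density, equal to $1$ in the fluid.

**Fixed obstacle.** Here $\xi\equiv0$, $u=0$ on $S$, and Newton's laws are dropped. We set $\rho\equiv1$. The set $S$ may be disconnected.

In both models $u$ is defined on all of $\mathbb R^2$. An initial velocity is *admissible, with circulation $\alpha$*, if it is divergence free in $\mathbb R^2$, rigid on $S$ (zero on $S$ in the fixed case), and
$$u_0=\alpha\Theta(1)+v_0,\qquad v_0\in L^2(\mathbb R^2).$$

Let $\mathcal V_\xi$ be the space of divergence-free $H^1$ fields that are rigid (respectively zero) on $S_\xi$. A *weak solution* consists of a locally Lipschitz $\xi$ with $\xi(0)=0$ and a divergence-free $u$ with $u(0)=u_0$, such that (1.1) holds,
$$u-\alpha\Theta(1)\in C_w([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1),$$
and
$$\Big[\int\rho u\cdot\varphi\Big]_0^t=\int_0^t\!\!\int\rho u\cdot(\partial_t+u\cdot\nabla)\varphi-\nabla u:\nabla\varphi\tag{1.2}$$
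for all $t>0$ and all $\varphi\in H^1(0,t;L^2)\cap L^2(0,t;H^1)$ with bounded support and $\varphi(s)\in\mathcal V_{\xi(s)}$ for almost every $s$.

### 1.2. Previous results

Without a body, Gallay and Wayne [GW] proved convergence to the Lamb–Oseen vortex for every integrable initial vorticity. Their method uses the vorticity equation, which has no convenient boundary condition on a no-slip wall.

*Free body.* The planar results concern a disk. Ervedoza, Hillairet and Lacave [EHL] obtained decay rates for small finite-energy data. Ferriere and Hillairet [FH] treated large data in $L^2\cap L^q$, $1<q<2$, when $\alpha=0$. For $\alpha\ne0$ they proved convergence to the vortex when $|\alpha|$ is small, the perturbation lies in $L^q$ and is small in $L^2$, and the initial vortex core is large.

*Fixed obstacle.* Iftimie, Karch and Lacave [IKL1] proved convergence for $|\alpha|$ below a threshold depending on $v_0$. Gallay and Maekawa [GM1] obtained the rate $t^{1/2-1/q}$ for all $v_0\in L^2\cap L^q$ when $|\alpha|\le\epsilon(q)$. For general $\alpha$ they proved that the energy of the perturbation grows at most logarithmically. The extensions [IKL2, Ma] also require small circulation.

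*Vanishing body.* Iftimie, Lopes Filho and Nussenzveig Lopes [ILN] identified the limit of a shrinking fixed obstacle when the circulation around it is small. The results for shrinking free bodies [LT, HI, FRZ] assume finite energy, so no point vortex appears in the limit.

Dalibard and Gallay [DG] recently treated large circulation in a different setting, that of a point vortex starting in the interior of a half-plane.

### 1.3. New results

**Theorem 1.** *In either model, let $\alpha\in\mathbb R$ and let $u_0$ be admissible with circulation $\alpha$. A global weak solution exists, and every weak solution has the following properties.*

*(a) There is $C=C(S,\rho_S,\alpha)$ such that*
$$\sup_{t\ge0}\|u(t)-\alpha\Theta(1+t)\|\le C(1+\|v_0\|).$$

*(b) As $t\to\infty$,*
$$\|u(t)-\alpha\Theta(t)\|^2+\int_t^{2t}\|\nabla(u-\alpha\Theta)(s)\|^2\,ds\longrightarrow0.$$

*(c) If $v_0\in L^q$ with $1<q<2$, the quantity in (b) is $O(t^{-2\mu})$, where $\mu=\frac1q-\frac12$.*

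*(d) For the free body, $|h'|+|\theta'|\to0$. Under the hypothesis of (c), $|h(t)|=O(t^\kappa)$ for every $\kappa>1-\frac1q$. In that case $h(t)=o(\sqrt t)$ and $\|u(t)-\alpha\Theta(t,\cdot-h(t))\|\to0$.*

*(e) For the fixed obstacle, $t^{1/2}\|\nabla(u-\alpha\Theta)(t)\|$ and $t^{1/2-1/p}\|(u-\alpha\Theta)(t)\|_p$, $2<p<\infty$, tend to zero. Under the hypothesis of (c) they are $O(t^{-\mu})$.*

**Theorem 2.** *Let $\gamma\in\mathbb R$, and let $\omega_0$ be bounded and compactly supported. In either model, let $u^\varepsilon$ be weak solutions for the body $\varepsilon S$, with density $\rho_S(\cdot/\varepsilon)$ in the free case. Suppose that*
$$u^\varepsilon(0)-\gamma\Theta(\varepsilon^2)-K*\omega_0$$
*is bounded in $L^2$ and tends weakly to zero as $\varepsilon\to0$. Then $u^\varepsilon$ converges in $L^2_{\rm loc}([0,\infty)\times\mathbb R^2)$ to the whole-plane Navier–Stokes solution with initial vorticity $\omega_0+\gamma\delta_0$.*

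The data of [ILN] satisfy this hypothesis. They equal $\gamma\varepsilon^{-1}H(\cdot/\varepsilon)+K*\omega_0+o_{L^2}(1)$, where the harmonic field $H$ of unit circulation satisfies $H-\Theta(1)\in L^2$.

Thus we remove the smallness assumptions from the convergence theorems of [IKL1, GM1, ILN]. For the free body we remove the restrictions on shape, circulation, size of the data and size of the core. In that model our gradient bounds are integrated in time, and we neither use nor claim uniqueness of weak solutions.

### 1.4. Method and tools

The key idea comes from [IKL1], which builds on [Ca]: after parabolic rescaling, the large-time limit is a vanishing-body limit. There it is applied to the Stokes equation, and smallness controls the nonlinear term. We apply it to the full coupled system.

This needs the scale-invariant bound (a), which is the main new estimate. We obtain it by combining the logarithmic energy estimate of [GM1], extended to a moving body, with a frequency splitting in the spirit of Schonbek [Sc]. We then show that every rescaled limit has integrable vorticity, so that the following two theorems apply.

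**Theorem A** (Gallagher–Gallay [GG, Theorems 1.1 and 1.2]). *For each finite measure $\nu$, the equation $\partial_t\omega+(K*\omega)\cdot\nabla\omega=\Delta\omega$ has exactly one mild solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and converges weak-$*$ to $\nu$ as $t\to0$.*

**Theorem B** (Gallay–Wayne [GW]; see [GM2, §2.1]). *Let $\alpha\in\mathbb R$ and $k>2$. The equation*
$$\partial_\tau f=\big(\Delta+\tfrac12x\cdot\nabla+1\big)f-\alpha\big(\Theta(1)\cdot\nabla f+(K*f)\cdot\nabla G(1)\big)$$
*defines a strongly continuous semigroup on $L^2(k)=L^2((1+|x|^2)^kdx)$. On functions of mean zero its norm is at most $Ce^{-\tau/2}$.*

We also use Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|\|\nabla f\|$ and the bound
$$\|f-e^{r\Delta}f\|\le\sqrt r\,\|\nabla f\|.\tag{1.3}$$
If $\mathbb P$ is the Leray projection in $\mathbb R^2$, the kernel of $e^{t\Delta}\mathbb P\operatorname{div}$ is bounded by $C(t+|x|^2)^{-3/2}$. Its $L^1$ norm is therefore at most $Ct^{-1/2}$.

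Finally, the Arzelà–Ascoli theorem and (1.3) give the usual compactness criterion.

**(C)** Let divergence-free fields $f_n$ be bounded in $L^\infty L^2\cap L^2H^1$ on a compact time interval. Suppose that for each divergence-free $\varphi\in H^3$ the functions $t\mapsto\int f_n\cdot\varphi$ are equicontinuous, up to errors tending uniformly to zero. Then a subsequence converges in $C_wL^2$ and strongly in $L^2_tL^2_{\rm loc}$.

## 2. Energy estimates and existence

Write $\alpha=\gamma+\beta$, fix $b\ge1$, and put
$$U(t)=\gamma\Theta(1+t)+\beta\Theta(b+t),\qquad v=u-U.$$
Theorem 1 uses $\beta=0$. In Sections 2–4, constants depend on $S$, $\rho_S$ and $|\gamma|+|\beta|$, but not on $b$ or on the solution.

We have $\partial_tU=\Delta U$ and, by radial symmetry, $U\cdot\nabla U=-\nabla\Pi$ for some $\Pi$. For $0\le s\le t$,
$$|\nabla^kU(t,x)|\le\frac{C_k}{(1+t+|x|^2)^{(k+1)/2}},\qquad \|U(t)-U(s)\|^2\le C\log\frac{1+t}{1+s}.\tag{2.1}$$
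The second bound follows from
$$\|\Theta(t)-\Theta(s)\|^2\le\frac1{2\pi}\int_0^\infty\big(e^{-r^2/4t}-e^{-r^2/4s}\big)\frac{dr}r=\frac1{4\pi}\log\frac ts.$$

We will make vector fields constant near the body, in the manner of [LT, FRZ]. Fix a radial $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. For $\varphi=\nabla^\perp\psi$ define
$$Z_{h,\varepsilon}\varphi=\nabla^\perp\Big[\chi\Big(\frac{x-h}\varepsilon\Big)\big(\psi(x)-\psi(h)-\nabla\psi(h)\cdot(x-h)\big)\Big].$$
This field is supported in $B(h,2\varepsilon)$, and $\varphi-Z_{h,\varepsilon}\varphi=\varphi(h)$ on $B(h,\varepsilon)$. If $h$ depends on time, $Z=Z_{h,\varepsilon}$ commutes with $\partial_t+h'\cdot\nabla$. Taylor's formula therefore gives
$$|Z\varphi|\le C\varepsilon\|\nabla\varphi\|_\infty,\quad |\nabla Z\varphi|\le C\|\nabla\varphi\|_\infty,\quad |\partial_tZ\varphi|\le C\big(\|\partial_t\varphi\|_\infty+|h'|\|\nabla\varphi\|_\infty\big).\tag{2.2}$$

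For a parameter $T\ge0$ set
$$\tau=1+T+t,\quad U_T(t)=U(T+t),\quad z=Z_{h(t),1}U_T,\quad W=U_T-z,\quad w=u-W.$$
Then $\|z\|_{H^1}\le C/\tau$. Also $w(t)\in\mathcal V_{\xi(t)}$ for almost every $t$. In the fixed case this uses $U_T(t,0)=0$.

**Lemma 3.** *Weak solutions exist for all admissible data. For every weak solution and every $T\ge0$, $w\in C([0,\infty);L^2)$, the function $E=\int\rho|w|^2$ is locally absolutely continuous, and*
$$E'+\|\nabla w\|^2\le C\int\frac{|w|^2}{\tau+|x|^2}\,dx+\frac C{\tau^2}(1+\|w\|^2).\tag{2.3}$$

*Proof.* **Step 1: the equation for $w$.** The density is transported by $u$, so $\frac d{dt}\int\rho a=\int\rho(\partial_t+u\cdot\nabla)a$ for compactly supported $a$. Taking $a=W\cdot\varphi$, we see that (1.2) is equivalent to
$$\Big[\int\rho w\cdot\varphi\Big]_0^t=\int_0^t\!\!\int\rho w\cdot(\partial_t+u\cdot\nabla)\varphi-\nabla w:\nabla\varphi-f\cdot\varphi,\tag{2.4}$$
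where
$$f=\rho(\partial_tW+u\cdot\nabla W)-\Delta W+\nabla\Pi(T+t)=w\cdot\nabla U_T+\Delta z+g.$$
The remainder $g$ is supported in $B=B(h,2)$. By (2.1) and (2.2),
$$|g|\le C\tau^{-3/2}+C\tau^{-1}(|w|+|h'|).$$
By (1.1),
$$|h'|+|\theta'|\le C\|u\|_{L^2(S_\xi)}\le C\big(\|w\|_{L^2(B)}+\tau^{-1/2}\big).\tag{2.5}$$
Consequently
$$\int|g||w|\le C\tau^{-2}+C\tau^{-1}\|w\|^2_{L^2(B)}\le C\tau^{-2}+C\tau^{-1}\|w\|\|\nabla w\|.$$
Also $|\int\Delta z\cdot w|\le C\tau^{-1}\|\nabla w\|$. By Young's inequality, (2.3) follows once we prove
$$E'=-2\|\nabla w\|^2-2\int f\cdot w.\tag{2.6}$$

**Step 2: proof of (2.6).** We use a change of variables of Inoue–Wakimoto type [IW]. The map $X_\xi(y)=h+R_{\theta\chi(y)}y$ is an area-preserving diffeomorphism. It is a rigid motion on $B(0,1)$ and a translation outside $B(0,2)$. Hence
$$\mathcal T_\xi e=(DX_\xi\,e)\circ X_\xi^{-1}$$
is an isomorphism of $L^2$ that maps $\mathcal V_0$ onto $\mathcal V_\xi$. Its derivative in $\xi$ is bounded from $H^1$ to $L^2$, locally uniformly in $\xi$.

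Let $\mathcal H$ be the $L^2$ closure of $\mathcal V_0$. It consists of the divergence-free $L^2$ fields that are rigid (respectively zero) on $S$. Define $M=M(\xi)$ on $\mathcal H$ by
$$(Me,\tilde e)=\int\rho\,\mathcal T_\xi e\cdot\mathcal T_\xi\tilde e=\int\rho(0,y)\,DX_\xi e\cdot DX_\xi\tilde e\,dy.$$
This operator is bounded, symmetric, coercive and smooth in $\xi$.

Put $\tilde w=\mathcal T_\xi^{-1}w$. Compactly supported fields are dense in $\mathcal V_0$, so (2.4) gives $(M\tilde w)'=\mathcal B$, where
$$\langle\mathcal B,e\rangle=\int\rho w\cdot(\partial_t+u\cdot\nabla)(\mathcal T_\xi e)-\nabla w:\nabla\mathcal T_\xi e-f\cdot\mathcal T_\xi e.$$
Ladyzhenskaya's inequality shows that $\mathcal B\in L^2_{\rm loc}([0,\infty);\mathcal V_0')$. Transport of $\rho$ gives, for almost every $t$ and all $e\in\mathcal V_0$,
$$(M'e,e)=2\int\rho\,\mathcal T_\xi e\cdot(\partial_t+u\cdot\nabla)(\mathcal T_\xi e).\tag{2.7}$$

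For $y$ smooth in time with values in $\mathcal V_0$,
$$(My,y)'=2\langle(My)',y\rangle-(M'y,y).\tag{2.8}$$
Extend $M$ and $\tilde w$ evenly to $t<0$, and let $\tilde w_\delta$ be a mollification in time. Since $M$ is locally Lipschitz in time, Friedrichs' commutator lemma gives $(M\tilde w_\delta)'\to(M\tilde w)'$ in $L^2_{\rm loc}\mathcal V_0'$. Applied to differences, (2.8) shows that $\tilde w_\delta$ is Cauchy in $C_{\rm loc}\mathcal H$. Thus $\tilde w$ is continuous and satisfies (2.8).

By (2.7), the first term of $2\langle\mathcal B,\tilde w\rangle$ cancels $(M'\tilde w,\tilde w)$. This proves (2.6).

**Step 3: existence.** Take $T=0$. Choose linearly independent, compactly supported $e_k$ with dense span in $\mathcal V_0$. We seek $\xi_n$ and $\tilde w_n\in\operatorname{span}(e_1,\dots,e_n)$ such that
$$(M\tilde w_n,e_k)'=\langle\mathcal B,e_k\rangle,\qquad k\le n.$$
Here all coefficients are formed from $\xi_n$ and $u_n=W+\mathcal T_{\xi_n}\tilde w_n$, and $\xi_n'$ is determined from $u_n$ by (1.1). We start from $\xi_n(0)=0$ and the orthogonal projection of $u_0-W(0)\in\mathcal H$.

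This is an ordinary differential system with continuous right-hand side. Its solutions satisfy (2.6), hence (2.3). They are therefore global. On bounded time intervals, $\xi_n$ is bounded in $W^{1,\infty}$, $\tilde w_n$ is bounded in $L^\infty\mathcal H\cap L^2\mathcal V_0$, and each family $(M\tilde w_n,e_k)$ is equicontinuous.

Along a subsequence, $\xi_n$ and $M(\xi_n)^{-1}$ converge uniformly. By (C), $\tilde w_n$ converges in $C_w\mathcal H$ and strongly in $L^2_tL^2_{\rm loc}$. Rigid fields on $S$ form a finite-dimensional space, so $\xi_n'$ converges uniformly as well.

We may thus pass to the limit and obtain $(M\tilde w)'=\mathcal B$. Pairing this equation with $\mathcal T_\xi^{-1}\varphi\in H^1\mathcal H\cap L^2\mathcal V_0$ gives (2.4). ∎

The next lemma extends the logarithmic estimate of [GM1], using their device of comparing with an older vortex.

**Lemma 4.** *There is $C_0\ge1$ such that, for $0\le s\le t$,*
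$$\|v(t)\|^2+\int_s^t\|\nabla v\|^2\le C_0\Big(\|v(s)\|^2+1+\log\frac{1+t}{1+s}\Big).\tag{2.9}$$

*Proof.* Apply (2.3) on $[s,t]$ with $T=t$. The integral of $1/\tau$ over this interval is at most $1$. Gronwall's lemma gives
$$\|w(t)\|^2+\int_s^t\|\nabla w\|^2\le C(\|w(s)\|^2+1).$$
Now $(v-w)(\sigma)=U(t+\sigma)-U(\sigma)-z(\sigma)$. By (2.1),
$$\|(v-w)(\sigma)\|^2\le C\Big(1+\log\frac{1+t}{1+\sigma}\Big),\qquad\|\nabla(v-w)(\sigma)\|^2\le\frac C{1+\sigma}.$$
The result follows. ∎

## 3. The effect of the body at large scales

For $0<\varepsilon\le\frac12$ let
$$v^\varepsilon(t,x)=\varepsilon^{-1}v(t/\varepsilon^2,x/\varepsilon),$$
and define $u^\varepsilon$ and $U^\varepsilon$ in the same way. Then $u^\varepsilon$ solves the problem for $\varepsilon S$, with centre $\varepsilon h(t/\varepsilon^2)$. Moreover $|U^\varepsilon|\le C(\varepsilon^2+t+|x|^2)^{-1/2}$. Put
$$F^\varepsilon=v^\varepsilon\otimes v^\varepsilon+U^\varepsilon\otimes v^\varepsilon+v^\varepsilon\otimes U^\varepsilon.$$
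The defect in the whole-plane equation is
$$\mathcal R^\varepsilon(t,\varphi)=\Big[\int v^\varepsilon\cdot\varphi\Big]_0^t-\int_0^t\!\!\int\Big(v^\varepsilon\cdot\partial_t\varphi-\nabla v^\varepsilon:\nabla\varphi+F^\varepsilon:\nabla\varphi\Big).$$

**Lemma 5.** *Let $0<a<1$, and let $\varphi\in C^1([0,t];H^3)$ be divergence free, with norm $N$ in that space. Set*
$$m=1+\sup_{[0,t]}\|v^\varepsilon\|,\qquad I^\varepsilon(t)=\int_0^t\big(\|\nabla v^\varepsilon\|+s^{-1/2}\|v^\varepsilon\|\big)\,ds.$$
*Then*
$$|\mathcal R^\varepsilon(t,\varphi)|\le C_aNm\Big((1+t)\varepsilon^a+\frac{I^\varepsilon(t)}{|\log\varepsilon|^{1/2}}\Big),\qquad I^\varepsilon(t)\le Cm\sqrt t.\tag{3.1}$$

*Proof.* By (2.9) and scaling, $\int_{s/2}^s\|\nabla v^\varepsilon\|^2\le Cm^2$ for $s\le t$. The bound on $I^\varepsilon$ follows by applying Cauchy–Schwarz on dyadic intervals.

For the first bound we work in the rescaled variables and drop the superscripts. By density we may assume that $\varphi=\nabla^\perp\psi$ is smooth with bounded support. Ladyzhenskaya's inequality gives
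$$\int_0^t(\|F\|+\|\nabla v\|)\le CmI.\tag{3.2}$$

*Fixed obstacle.* Choose a smooth $\zeta$ equal to $0$ on $(-\infty,a]$ and to $1$ on $[1,\infty)$. Set
$$y=\nabla^\perp\Big[\zeta\Big(\frac{\log|x|}{\log\varepsilon}\Big)\big(\psi(x)-\psi(0)\big)\Big].$$
The derivatives of the cutoff of order $k=1,2$ are supported in $\varepsilon\le|x|\le\varepsilon^a$ and bounded by $C_a|x|^{-k}/|\log\varepsilon|$. Hence
$$\|y\|+\|\partial_ty\|\le C_aN\varepsilon^a,\qquad\|\nabla y\|\le C_aN|\log\varepsilon|^{-1/2}.$$
The field $\varphi-y$ vanishes on the obstacle, and $U$ solves the whole-plane equation. So $\mathcal R(t,\varphi-y)=0$. Estimating $\mathcal R(t,y)$ with (3.2) proves the claim.

*Free body.* Take $y=Z_{h,\varepsilon}\varphi$. Then $\varphi-y$ is allowed in (1.2) and equals $\varphi(s,h(s))$ on the body. Subtracting the equation for $U$ gives
$$\mathcal R(t,\varphi)=\mathcal R(t,y)-\Big[\int(\rho-1)u\cdot\varphi(s,h(s))\,dx\Big]_0^t+\int_0^t\!\!\int(\rho-1)u\cdot\frac d{ds}\varphi(s,h(s)).\tag{3.3}$$
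Let $d(s)=\|v\|_{L^2(B(h,2\varepsilon))}+\|U\|_{L^2(B(h,2\varepsilon))}$. The first inequality in (2.5) rescales to $\varepsilon|h'|\le Cd$. Also
$$d\le Cm,\qquad d^2\le C\varepsilon\|v\|\|\nabla v\|+\frac{C\varepsilon^2}{\varepsilon^2+s}\le C\varepsilon\big(m\|\nabla v\|+s^{-1/2}\big).$$

By (2.2), $\|y\|_{H^1}\le CN\varepsilon$ and $|\partial_ty|\le CN(1+|h'|)$. All endpoint terms in (3.3) are thus at most $CN\varepsilon m$. The terms containing $\nabla y$ are at most $CN\varepsilon mI$.

The remaining terms are the one containing $\partial_ty$ and the last one in (3.3). Together they are at most
$$CN\int_0^t\varepsilon(1+|h'|)\,d\le CN\int_0^t(\varepsilon d+d^2)\le CN\varepsilon m(1+t+I).$$
This proves (3.1). ∎

## 4. The uniform bound

Let $m(s)=1+\sup_{[0,s]}\|v\|$.

**Lemma 6.** *For $s\ge1$ and $0<\delta\le\frac12$, with $m=m(s)$,*
$$\|v(s)\|\le\|e^{s\Delta}v(0)\|+\frac{\sqrt s\,\|\nabla v(s)\|}\delta+C\Big(\delta^2m^2+\delta^{1/2}m+\frac{\delta m^2}{|\log\delta|^{1/2}}\Big).\tag{4.1}$$

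*Proof.* Take $\varepsilon=\delta/\sqrt s\le\delta$, so that time $s$ becomes $\delta^2$. By (1.3),
$$\|v(s)\|=\|v^\varepsilon(\delta^2)\|\le\|e^\Delta v^\varepsilon(\delta^2)\|+\delta^{-1}\sqrt s\,\|\nabla v(s)\|.$$

Let $\varphi_0$ be divergence free with $\|\varphi_0\|=1$. Apply Lemma 5 on $[0,\delta^2]$ with $a=\frac12$ and $\varphi(\sigma)=e^{(1+\delta^2-\sigma)\Delta}\varphi_0$. Then $N\le C$ and $\partial_t\varphi+\Delta\varphi=0$.

The initial term is at most $\|e^{\delta^2\Delta}v^\varepsilon(0)\|=\|e^{s\Delta}v(0)\|$. The nonlinear term satisfies
$$\Big|\int_0^{\delta^2}\!\!\int F^\varepsilon:\nabla\varphi\Big|\le C\int_0^{\delta^2}(m^2+\sigma^{-1/2}m)\,d\sigma\le C(\delta^2m^2+\delta m).$$
The defect is at most $C(\delta^{1/2}m+\delta m^2|\log\delta|^{-1/2})$. Take the supremum over $\varphi_0$. ∎

**Proposition 7.** $\ \sup_{t\ge0}\|v(t)\|\le C(1+\|v(0)\|)$.

*Proof.* The idea is that a large perturbation must have been large over a long interval of logarithmic time. At some moment in that interval its scaled gradient is of order one, and (4.1) applies.

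It suffices to bound $m=m(t)$ at times when $m(t)=1+\|v(t)\|$. We may assume that $m$ exceeds a large constant, fixed below. In particular we assume $\|v(t)\|\ge m/2$ and
$$\ell:=\frac{m^2}{16C_0}\ge2.$$
Put $c=(8C_0)^{-1/2}$. Since $C_0(1+\ell)\le m^2/8$, estimate (2.9) gives
$$\|v(s)\|\ge cm\quad\text{whenever }0\le s\le t\text{ and }\log\frac{1+t}{1+s}\le\ell.\tag{4.2}$$
If this applies to $s=0$, we are done.

Otherwise $\log(1+t)>\ell$. Define $s_0$ by $\log\frac{1+t}{1+s_0}=\ell/2$. Then $s_0\ge1$, and (2.9) gives
$$\int_{s_0}^t\|\nabla v\|^2\le C_0(m^2+1+\ell)\le C_1^2\,\frac\ell2=C_1^2\int_{s_0}^t\frac{ds}{1+s},$$
where $C_1$ depends only on $C_0$. So there is $s\in[s_0,t]$ with $\sqrt s\,\|\nabla v(s)\|\le C_1$.

Apply (4.1) at this time with $\delta=2C_1/(cm)$, which is at most $\frac12$ for large $m$. Using (4.2) and $m(s)\le m$, we get
$$cm\le\|v(0)\|+\frac{cm}2+C\Big(1+m^{1/2}+\frac m{|\log\delta|^{1/2}}\Big).$$
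The last term is $o(m)$ as $m\to\infty$. It is therefore at most $cm/4$ once $m$ exceeds a fixed constant, and then $m\le4\|v(0)\|/c$. ∎

With $\beta=0$ this proves Theorem 1(a).

## 5. The vanishing body: proof of Theorem 2

**Step 1: compactness.** Rescale $u^\varepsilon$ to a solution for $S$, and use the reference flow with $\beta=\int\omega_0$ and $b=\varepsilon^{-2}$. In the variables of the theorem,
$$U^\varepsilon(t)=\gamma\Theta(\varepsilon^2+t)+\beta\Theta(1+t),\qquad v^\varepsilon(0)\rightharpoonup\bar v_0:=K*\omega_0-\beta\Theta(1).$$
The field $\bar v_0$ is bounded and is $O(|x|^{-2})$ at infinity. Its curl $\eta_0$ is integrable.

The constants in Sections 2–4 do not depend on $b$. Proposition 7 and Lemma 4 therefore give, uniformly in $\varepsilon$ and $t$,
$$\|v^\varepsilon(t)\|^2+\int_{t/2}^t\|\nabla v^\varepsilon\|^2\le C.\tag{5.1}$$
By Lemma 5, $\mathcal R^\varepsilon(t,\varphi)\to0$ locally uniformly in $t$. For time-independent $\varphi\in H^3$,
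$$\Big|\int v^\varepsilon\cdot\Delta\varphi+F^\varepsilon:\nabla\varphi\Big|\le C_\varphi(1+t^{-1/2}).$$

Apply (C) on compact subintervals of $(0,\infty)$, and use these bounds near $t=0$. A subsequence of $v^\varepsilon$ converges to some $\bar v$, weakly in $L^2$ at each time and strongly in $L^2_{\rm loc}([0,\infty)\times\mathbb R^2)$. In the latter space we also have
$$U^\varepsilon\to\bar U:=\gamma\Theta(t)+\beta\Theta(1+t).$$

The limit $\bar v$ satisfies (5.1) and has zero defect. Testing with solutions of the backward heat equation yields
$$\bar v(t)=e^{t\Delta}\bar v_0-\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}F\,ds,\qquad F=\bar v\otimes\bar v+\bar U\otimes\bar v+\bar v\otimes\bar U.\tag{5.2}$$
It remains to show that $\bar u=\bar U+\bar v$ belongs to the uniqueness class of Theorem A.

**Step 2: $F$ is bounded in $L^1$.** Rescale $[t/2,t]$ to $[1/2,1]$. There $\bar v$ is a finite-energy solution of the planar Navier–Stokes equations perturbed by the smooth field $\bar U$. The energy and all derivatives of $\bar U$ are bounded independently of $t$. Classical two-dimensional regularity shows that $\bar v$ is smooth for $t>0$, with $\|\nabla^k\bar v(t)\|\le C_kt^{-k/2}$.

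In particular $\|\bar v\|_4+\|\bar U\|_4\le Ct^{-1/4}$, so $\|F\|_{4/3}\le Ct^{-1/4}$. Then (5.2) gives
$$\|\bar v(t)-e^{t\Delta}\bar v_0\|_{4/3}\le Ct^{1/4}.$$
Since $|\bar U|\le C/|x|$ and $|x|^{-1}\in L^1+L^4$,
$$\int|\bar U||\bar v|\le C\big(\|\bar v_0\|_\infty+\|\bar v_0\|_{4/3}\big)+\|\bar U\|_4\|\bar v-e^{t\Delta}\bar v_0\|_{4/3}\le C.$$
Hence $\|F(t)\|_1\le C$ for all $t>0$.

**Step 3: the vorticity is bounded in $L^1$.** Let $\eta=\operatorname{curl}\bar v$ and $\Xi=\operatorname{curl}\bar U$. Then
$$\operatorname{curl}\operatorname{div}F=\operatorname{div}(\bar u\eta+\bar v\Xi).$$
Take the curl of (5.2), and use this identity for $s>t/2$. For $p\in\{1,\frac43\}$ we obtain
$$\|\eta(t)\|_p\le Ct^{\frac1p-1}\|\eta_0\|_1+\frac Ct\int_0^{t/2}\|F\|_p\,ds+C\int_{t/2}^t\frac{\|\bar u\eta+\bar v\Xi\|_p}{\sqrt{t-s}}\,ds.$$

For $p=\frac43$ the last numerator is at most $\|\bar u\|_4\|\eta\|+\|\bar v\|\|\Xi\|_4\le Cs^{-3/4}$. Thus $\|\eta(t)\|_{4/3}\le Ct^{-1/4}$.

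For $p=1$ it is then at most $\|\bar u\|_4\|\eta\|_{4/3}+\|\bar v\|\|\Xi\|\le Cs^{-1/2}$. Thus $\|\eta(t)\|_1\le C$.

**Step 4: identification.** The vorticity $\omega=\Xi+\eta$ is bounded in $L^1$. Since $\bar u\in L^4$ and $\omega\in L^{4/3}$, we have $\bar u=K*\omega$.

For positive times $\omega$ is a smooth solution of the vorticity equation, and both $\omega$ and $\bar u\omega$ are locally bounded in time with values in $L^1\cap L^\infty$. It is therefore a mild solution, continuous in that space.

Finally, $\omega(t)\to\gamma\delta_0+\omega_0$ in distributions as $t\to0$. The $L^1$ bound upgrades this to weak-$*$ convergence of measures. Theorem A identifies $\bar u$, so the whole family converges. ∎

## 6. Convergence in energy: proof of Theorem 1(b)

From now on $\beta=0$, so $v(t)=u(t)-\alpha\Theta(1+t)$. Constants may depend on the solution. Since
$$\|\nabla^k(\Theta(1+t)-\Theta(t))\|=O(t^{-1-k/2}),$$
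it suffices to prove the decay estimates for $v$.

Use (2.3) with $T=0$, Proposition 7, and $\|v-w\|_{H^1}\le C/(1+t)$. For $0<s\le t$ we get
$$\|v(t)\|^2+\int_s^t\|\nabla v\|^2\le C\Big(\|v(s)\|^2+J_v(s,t)+\frac1{1+s}\Big),\tag{6.1}$$
where
$$J_v(s,t)=\int_s^t\!\!\int\frac{|v(\sigma,x)|^2}{\sigma+|x|^2}\,dx\,d\sigma.$$

The rescaled data $\varepsilon^{-1}v_0(\cdot/\varepsilon)$ tend weakly to zero in $L^2$. Theorem 2, with $\omega_0=0$ and $\gamma=\alpha$, gives $v^\varepsilon\to0$ in $L^2_{\rm loc}$. For fixed $\lambda>1$ and $\varepsilon=t^{-1/2}$, it follows that
$$J_v(t/\lambda,t)=J_{v^\varepsilon}(1/\lambda,1)\longrightarrow0\qquad(t\to\infty),\tag{6.2}$$
because the region $|x|>R$ contributes at most $CR^{-2}$.

By (6.1) and (6.2), $\int_{t/\lambda}^t\|\nabla v\|^2\le C$ for all sufficiently large $t$, with $C$ independent of $\lambda$. So there is $s\in[t/\lambda,t]$ with $s\|\nabla v(s)\|^2\le C/\log\lambda$. Lemma 6 and Proposition 7 give
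$$\|v(s)\|\le\|e^{s\Delta}v_0\|+\frac C{\delta\sqrt{\log\lambda}}+C\delta^{1/2}.$$

The first term tends to zero as $t\to\infty$. Applying (6.1) on $[s,t]$ and using (6.2) again, we obtain
$$\limsup_{t\to\infty}\|v(t)\|\le\frac C{\delta\sqrt{\log\lambda}}+C\delta^{1/2}.$$
Let $\lambda\to\infty$ and then $\delta\to0$. This proves $\|v(t)\|\to0$.

Estimate (6.1) also gives
$$\int_t^{2t}\|\nabla v\|^2\le C\Big(\sup_{[t,2t]}\|v\|^2+\frac1{1+t}\Big),\tag{6.3}$$
which completes the proof. ∎

## 7. The rate: proof of Theorem 1(c)

We will rescale once more, this time normalizing the amplitude. The limit solves the linearized equation, for which we need a uniqueness lemma.

**Lemma 8.** *Let $0<\mu<\frac12$. Suppose that $V\in L^2_{\rm loc}((0,1];H^1)$, $\|V(t)\|\le t^{-\mu}$, and*
$$V(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}F\,ds,\qquad F=\alpha(\Theta\otimes V+V\otimes\Theta).\tag{7.1}$$
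*Then $V=0$.*

*Proof.* Linear parabolic regularity on $[t/2,t]$ shows that $V$ is smooth and $\|\nabla V(t)\|\le Ct^{-1/2-\mu}$. Set
$$\langle x\rangle_t=(1+|x|^2/t)^{1/2},\qquad |f|_{k,t}=\|\langle x\rangle_t^kf\|.$$
We will use
$$\langle x\rangle_t\le\sqrt2\,\langle x-y\rangle_{t-s}\langle y\rangle_s\quad(0<s<t),\qquad|\Theta(s)f|_{k+1,s}\le Cs^{-1/2}|f|_{k,s}.\tag{7.2}$$

*Weights for the velocity.* The kernel in (7.1), multiplied by $\langle x\rangle_{t-s}^{1/2}$, has $L^1$ norm at most $C(t-s)^{-1/2}$. By (7.2) and Young's inequality,
$$|V(t)|_{1/2,t}\le C\int_0^t(t-s)^{-1/2}s^{-1/2-\mu}\,ds\le Ct^{-\mu}.$$
Hence $|F(s)|_{3/2,s}\le Cs^{-1/2-\mu}$. By Cauchy–Schwarz, $\|F(s)\|_1\le Cs^{-\mu}$.

Next use $\langle x\rangle_t^{3/2}\le C\big(\langle y\rangle_s^{3/2}+t^{-3/4}|x-y|^{3/2}\big)$. The kernel multiplied by $|x|^{3/2}$ has $L^2$ norm at most $C(t-s)^{-1/4}$. So
$$|V(t)|_{3/2,t}\le C\int_0^t\Big((t-s)^{-1/2}s^{-1/2-\mu}+t^{-3/4}(t-s)^{-1/4}s^{-\mu}\Big)ds\le Ct^{-\mu}.$$
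Thus $|F(s)|_{5/2,s}\le Cs^{-1/2-\mu}$.

*Weights for the vorticity.* The function $\eta=\operatorname{curl}V$ satisfies
$$\eta(t)=-\int_0^{t/2}e^{(t-s)\Delta}\operatorname{curl}\operatorname{div}F\,ds-\alpha\int_{t/2}^te^{(t-s)\Delta}\operatorname{div}(\Theta\eta+VG)\,ds.$$
These kernels have Gaussian decay, and $|VG|_{k,s}\le C_ks^{-1-\mu}$. For $1\le k\le\frac52$, (7.2) therefore gives
$$|\eta(t)|_{k,t}\le Ct^{-1/2-\mu}+C\int_{t/2}^t(t-s)^{-1/2}s^{-1/2}|\eta(s)|_{k-1,s}\,ds.$$
Taking $k=1,2,\frac52$ in turn yields $|\eta(t)|_{5/2,t}\le Ct^{-1/2-\mu}$.

In particular $\eta\in L^1$ and $V=K*\eta$. Moreover $\int\eta=0$, since otherwise $\widehat V$ would not be square integrable near the origin.

*Conclusion.* For $\tau\le0$ put $f(\tau,x)=e^\tau\eta(e^\tau,e^{\tau/2}x)$. This is a mild solution of the equation in Theorem B. It has mean zero and $\|f(\tau)\|_{L^2(5/2)}\le Ce^{-\mu\tau}$. Hence, for $\sigma<\tau$,
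$$\|f(\tau)\|_{L^2(5/2)}\le Ce^{-(\tau-\sigma)/2}e^{-\mu\sigma}.$$
Since $\mu<\frac12$, letting $\sigma\to-\infty$ gives $f=0$. ∎

*Proof of Theorem 1(c).* By (6.3), it suffices to bound $t^\mu\|v(t)\|$. Suppose it is unbounded. Choose $t_n\to\infty$ with
$$t_n^\mu\|v(t_n)\|=\max_{0\le t\le t_n}t^\mu\|v(t)\|\longrightarrow\infty.$$
Put $\varepsilon_n=t_n^{-1/2}$, $d_n=\|v(t_n)\|$ and $V_n=v^{\varepsilon_n}/d_n$. Then $d_n\to0$ by part (b), and
$$\frac{\varepsilon_n^{2\mu}}{d_n}\to0,\qquad\|V_n(1)\|=1,\qquad\|V_n(t)\|\le t^{-\mu}\quad(0<t\le1).$$
Also $\|V_n(0)\|_q=\varepsilon_n^{2\mu}d_n^{-1}\|v_0\|_q\to0$.

Since $(1+s)^{-1}\le s^{-2\mu}$, rescaling (6.1) gives
$$\|V_n(t)\|^2+\int_s^t\|\nabla V_n\|^2\le C\big(\|V_n(s)\|^2+J_{V_n}(s,t)\big)+o(1)\,s^{-2\mu},\tag{7.3}$$
uniformly for $0<s\le t\le1$. In particular $\int_{t/2}^t\|\nabla V_n\|^2\le Ct^{-2\mu}$. Summing over dyadic intervals gives $I^{\varepsilon_n}(1)\le Cd_n$.

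Lemma 5 with $a=2\mu$ now shows that
$$d_n^{-1}\mathcal R^{\varepsilon_n}(t,\varphi)\longrightarrow0,\tag{7.4}$$
uniformly for $t\le1$ and for test fields with bounded norm $N$.

The quadratic part of $F^{\varepsilon_n}/d_n$ has $L^1$ norm at most $Cd_nt^{-2\mu}$. Its linear part has $L^2$ norm at most $Ct^{-1/2-\mu}$. Both bounds are integrable at $t=0$. By (C) and (7.4), a subsequence of $V_n$ converges in $L^2_{\rm loc}((0,1]\times\mathbb R^2)$ to a field satisfying the hypotheses of Lemma 8. The limit is therefore zero.

As in (6.2), $J_{V_n}(s,1)\to0$ for each $s>0$. Together with the integrable bound at $t=0$, this gives
$$\int_0^1\|U^{\varepsilon_n}\otimes V_n\|\,dt\longrightarrow0.$$

Fix $r>0$. In (7.4) take $\varphi(s)=e^{(r+t-s)\Delta}\varphi_0$, with $\varphi_0$ divergence free and $\|\varphi_0\|=1$. We obtain
$$\sup_{t\le1}\|e^{r\Delta}V_n(t)\|\le C_r\Big(\|V_n(0)\|_q+d_n+\int_0^1\|U^{\varepsilon_n}\otimes V_n\|\Big)+o(1)\longrightarrow0.$$
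By (1.3), $\limsup_n\int_{1/2}^1\|V_n\|^2\le Cr$. Since $r$ is arbitrary, this integral tends to zero.

Finally take $t=1$ in (7.3) and average over $s\in[\frac12,1]$. We get $\|V_n(1)\|\to0$, a contradiction. ∎

## 8. Proof of Theorem 1(d) and (e)

**The free body.** By (2.5),
$$|h'|+|\theta'|\le C\big(\|v\|+(1+t)^{-1/2}\big)\longrightarrow0.$$

Since $h$ is the centre of mass, $m_Sh'=\int_{S_\xi}\rho u$. Since $h\cdot U(t,h)=0$, we have for $2<p<\infty$ and almost every $t$
$$\frac d{dt}|h|\le|h'-U(t,h)|\le C\|v\|_p+\frac C{1+t}.$$
The Gagliardo–Nirenberg inequality and part (c) give, for $t\ge1$,
$$\int_t^{2t}\|v\|_p\le C_p\int_t^{2t}\|v\|^{2/p}\|\nabla v\|^{1-2/p}\le C_p\,t^{\frac12-\mu+\frac1p}.$$
Summing over dyadic intervals yields $|h(t)|=O(t^{1-1/q+1/p})$, and $p$ can be taken arbitrarily large.

The last assertion of (d) follows from $\|\Theta(t,\cdot-h)-\Theta(t)\|\le C|h|t^{-1/2}$. ∎

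**The fixed obstacle.** Let $A$ be the Stokes operator and $P$ the Leray projection in $\mathbb R^2\setminus S$. By the usual two-dimensional uniqueness argument, $u$ is the solution constructed in [GM1], and $v$ is continuous in $H^1$ for $t>0$. We use the standard estimate
$$\|\nabla e^{-tA}Pf\|\le C_pt^{-1/p}\|f\|_p,\qquad1<p\le2,\tag{8.1}$$
for which see [GM1, §3].

With $T=0$, the field $w$ solves
$$\partial_tw+Aw=-P(w\cdot\nabla w+W\cdot\nabla w+w\cdot\nabla W+f_0).$$
Here $f_0=\partial_tW+W\cdot\nabla W-\Delta W+\nabla\Pi$ is supported in $B(0,2)$ and bounded by $C/t$. Moreover
$$\|w\cdot\nabla w+W\cdot\nabla w+w\cdot\nabla W\|_{4/3}\le C\big(\|w\|^{1/2}\|\nabla w\|^{3/2}+t^{-1/4}\|\nabla w\|+t^{-3/4}\|w\|\big).$$

Let $q$ be as in (c) if that hypothesis holds, and arbitrary in $(1,2)$ otherwise. Put $\mu=\frac1q-\frac12$. For $s\le t\le(1+\delta)s$ with $0<\delta\le1$, set
$$d=\sup_{[s,2s]}\|w\|,\qquad Y(t)=\sup_{s\le\sigma\le t}(\sigma-s)^{1/2}\|\nabla w(\sigma)\|.$$
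Apply Duhamel's formula from time $s$. Use (8.1) with $p=2$ for $w(s)$, with $p=q$ for $f_0$, and with $p=\frac43$ for the other terms. This gives
$$Y\le C\big(d+s^{-\mu}+\delta^{1/4}Y+d^{1/2}Y^{3/2}\big).$$

Fix $\delta$ with $C\delta^{1/4}\le\frac14$. The function $Y$ is continuous, $Y(s)=0$, and $d\to0$ as $s\to\infty$. A continuity argument gives $Y((1+\delta)s)\le2C(d+s^{-\mu})$ for large $s$.

With parts (b) and (c), this proves the gradient assertions in (e). The $L^p$ assertions follow from the Gagliardo–Nirenberg inequality. ∎
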